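# Bounded Widom factors in the complex plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Chebyshev polynomials of every planar continuum satisfy $\|T_n\|_K\le C_0\operatorname{cap}(K)^n$ with an absolute constant $C_0$. More generally, we characterize the compact subsets of $\mathbb C$ with bounded Widom factors. The regular ones are exactly the Parreau–Widom sets. We deduce a Szegő theorem for measures on all these sets, with no smoothness assumption. We also find the exact asymptotics of the Widom factors for every finite union of continua whose outer boundary has finite length, including systems of arcs and curves.

## 1. Introduction

Let $K\subset\mathbb C$ be compact with positive logarithmic capacity, and let $T_n$ be the monic polynomial of degree $n$ with least supremum norm on $K$. The *Widom factors* are
$$W_n=\|T_n\|_K/\operatorname{cap}(K)^n .$$
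Classically, $W_n\ge1$ and $W_n^{1/n}\to1$. The basic question is for which $K$ they are bounded.

Let $\Omega$ be the unbounded component of $\widehat{\mathbb C}\setminus K$, let $\omega$ be the equilibrium measure, and put
$$g(z)=\int\log|z-x|\,d\omega(x)-\log\operatorname{cap}K,\qquad X=\{x\in K:g(x)>0\}.$$
The set $X$ is polar, and $K$ is called regular if $X$ is empty. If $g$ is continuous on $\mathbb C$, it is the Green function of the regular domain $\Omega_0=\Omega\cup X$. Define
$$PW=\sum_{c}g(c),\qquad BC=\sum_{x\in X}g(x),\qquad \Lambda=PW+BC,$$
where $c$ runs over the critical points of $g$ in $\Omega_0\setminus\{\infty\}$, with multiplicity. If $g$ is discontinuous, put $PW=\Lambda=\infty$.

Thus $\Lambda<\infty$ means that $\mathbb C\setminus\Omega$ is a regular Parreau–Widom set together with a Blaschke sequence of isolated points. For a continuum, $\Lambda=0$.

### Previous results

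For regular $K\subset\mathbb R$, Christiansen, Simon and Zinchenko [CSZ1] proved $W_n\le2e^{PW}$. The converse, that boundedness implies $PW<\infty$, was proved under an arithmetic hypothesis in [CSYZ] and for all regular real sets by Alpan and Zinchenko [AZ]. The latter paper also proves a four-way Szegő theorem on the line, extending [Chr].

In the plane, Widom [Wid] proved boundedness for finite unions of smooth curves and arcs. Andrievskii [An2] treated quasidisks and quasiconformal arcs; see also [AN]. For a general continuum, or a finite union of continua, the best bound was $W_n=O(\log n)$ [An1]. Boundedness in this case is the subject of [CSZ2, §5] and [CSZ3, Open Problem 3.1]. Boundedness for planar Parreau–Widom sets was asked in [CSZ1]. That question and its planar converse are both recorded as open in [Bay].

Exact asymptotics were known for systems of smooth closed curves or of real intervals [Wid], and for certain symmetric systems of curves and intervals [TY]. They were recently found for one piecewise Dini-smooth curve [MRW] and for one analytic arc [BERW]. The case of several arcs and curves is posed as open in [BERW].

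### New results

Put $C_0=10^9$.

**Theorem 1.** *For every compact $K\subset\mathbb C$ of positive capacity:*

*(a) $W_n\le C_0e^{3\Lambda}$ for all $n\ge1$.*

*(b) $e^{\Lambda/2}\le\limsup_n W_n\le C_0e^{\Lambda}$.*

*Hence $(W_n)$ is bounded if and only if $\Lambda<\infty$. In particular, it is bounded if $K$ has finitely many components, and $W_n\le C_0$ for every continuum and every $n$.*

The exponent in the upper bound of (b) is optimal, since $\limsup W_n=2e^{PW}$ for generic finite unions of intervals [CSZ3, §2].

For $0<p<\infty$, let $\mu=w\,\omega+\mu_s$ be a finite positive measure with support $K$, where $\mu_s\perp\omega$. For $p=\infty$, let $w:K\to[0,\infty)$ be upper semicontinuous, with $\{w>0\}$ dense in $K$. Let $W_{p,n}\operatorname{cap}(K)^n$ be the infimum of $\|P\|_{L^p(\mu)}$, respectively $\|wP\|_K$, over monic $P$ of degree $n$. Put
$$S=\exp\int\log w\,d\omega,\qquad S_p=S^{1/p}\quad(p<\infty),\qquad S_\infty=S.$$

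**Theorem 2 (Szegő theorem in the plane).**

*(a) If $\Lambda<\infty$ and $0<p\le\infty$, then $S_p\le\inf_nW_{p,n}$ and $\limsup_nW_{p,n}\le C_0e^{\Lambda}S_p$.*

*(b) If $S>0$ and $2\le p\le\infty$, then $\limsup_nW_{p,n}\ge e^{PW/2+BC}S_p$.*

*Consequently, for $2\le p\le\infty$, any three of the conditions $PW<\infty$, $BC<\infty$, $S>0$ and $0<\limsup W_{p,n}<\infty$ imply the fourth.*

The first inequality in (a) is well known and follows from Jensen's inequality, since $\int\log|P|\,d\omega\ge n\log\operatorname{cap}K$. Theorem 1(b) follows from the case $p=\infty$, $w=1$.

Let $\Phi$ be the multivalued analytic function with $|\Phi|=e^g$ and $\Phi(z)\sim z/\operatorname{cap}K$ at infinity. Multivalued functions are regarded as functions on the universal cover, with a fixed lift of $\infty$.

Suppose that $K$ is a finite union of nondegenerate continua and that $\partial\Omega$ has finite length, that is, finite one-dimensional Hausdorff measure. Then $\omega$-almost every boundary point is approached from $\Omega$ on one side or on two. Write
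$$\|F\|_*=\operatorname{ess\,sup}\,(|F_+|+|F_-|),$$
where $F_\pm$ are the boundary values of $F$, and $F_-=0$ at one-sided points. Section 6 makes this precise. Let $M_n$ be the infimum of $\|F\|_*$ over bounded multivalued analytic $F$ on $\Omega$ such that $F(\infty)=1$ and $F\Phi^n$ is single-valued.

**Theorem 3.** *For such $K$, we have $W_n-M_n\to0$. If $K$ is connected, let $\varrho$ be the outer function on $\Omega$ with $\varrho(\infty)>0$ and*
$$|\varrho_\pm|=\frac{|\Phi'_\pm|}{|\Phi'_+|+|\Phi'_-|}.$$
*Then $W_n\to1/\varrho(\infty)\in[1,2]$, and $T_n/(\operatorname{cap}(K)\Phi)^n\to\varrho/\varrho(\infty)$ locally uniformly in $\Omega$.*

In particular, $W_n\to1$ for every rectifiable Jordan curve. The Christiansen–Simon–Zinchenko conjecture [CSZ3, Conjecture 3.4], in the form stated in [BERW], holds for every rectifiable arc. The extremal problem for $\|\cdot\|_*$ was formulated and solved for one smooth arc in [BERW].

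We have not optimized $C_0$. We do not decide whether $3\Lambda$ can be replaced by $\Lambda$ in Theorem 1(a), or whether the converse extends to $p<2$.

**Method.** By duality, $\|T_n\|_K$ is the first nonzero coefficient of the Cauchy transform of a measure of norm one. Differentiating this transform twice multiplies the coefficient by about $n^2$ and localizes the kernel. Jensen's formula then requires only a bound for a *geometric mean* on the level $g\approx1/n$. We prove that bound using a covering lemma and Hardy's inequality. For the converse, we adapt the idea of [AZ] of averaging $\log W_{2,n}$ through a determinant.

## 2. Preliminaries

We use standard potential theory [Ran, AG] and scale so that $\operatorname{cap}K=1$.

For $t>0$, let $\omega_t=\frac1{2\pi}\Delta\max(g,t)$. This is the harmonic measure at infinity of $\{z\in\Omega:g(z)>t\}$. It tends weakly to $\omega$ as $t\to0$, and
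$$\int\log|z-x|\,d\omega_t(x)=\max(g(z),t).\tag{2.1}$$

For the rest of this section, assume that $g$ is continuous. Put $\Omega_t=\{g>t\}\cup\{\infty\}$ and $L_t=\{g=t\}$. Then $d\omega_t=\frac1{2\pi}|\nabla g|\,|dz|$ on $L_t$. With $dA$ denoting area, the coarea formula gives
$$\mathbf 1_{\{a<g<b\}}|\nabla g|^2\,dA=2\pi\int_a^b\omega_t\,dt .\tag{2.2}$$

If $f$ is meromorphic in $\Omega_0$ and $f(z)\sim cz^j$ at infinity, Jensen's formula reads
$$\int\log|f|\,d\omega_t=\log|c|+jt+\sum_{f(a)=0}(g(a)-t)^+-\sum_{f(a)=\infty}(g(a)-t)^+,\tag{2.3}$$
where the sums are over finite zeros and poles. We also have $\Phi'/\Phi=2\partial g\sim1/z$ and $|2\partial g|=|\nabla g|$.

When $\Lambda<\infty$, let $\Sigma$ list the critical points, with multiplicity, together with the points of $X$. Then $\Lambda=\sum_{a\in\Sigma}g(a)$, and $\Sigma$ is discrete in $\Omega_0$. Let $q(s)$ be the number of entries of $\Sigma$ with $g(a)>s$. By dominated convergence,
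$$s\,q(s)\le\sum_{a\in\Sigma}\min(g(a),s)\longrightarrow0\qquad(s\to0).\tag{2.4}$$
Let $G=\sum_{a\in\Sigma}g_{\Omega_0}(\cdot,a)$ be the sum of the Green functions with these poles. It is nonnegative and harmonic off $\Sigma$, and $G(\infty)=\Lambda$.

## 3. The main estimate

Assume $\Lambda<\infty$. Fix $s>0$ and a probability measure $\sigma$ on $K$. On the collar $\{2s<g<3s\}$, consider the probability measure
$$m=m_s=\frac1s\int_{2s}^{3s}\omega_t\,dt=\frac{|\nabla g|^2}{2\pi s}\,dA .$$
Off the finitely many points of $\Sigma$ in the collar, define
$$d(\zeta)=\operatorname{dist}(\zeta,K),\qquad r=\frac{s}{|\nabla g|},\qquad D=\max\Big(1,\frac r{4d}\Big),$$
$$U(\zeta)=\frac{s^2}{|\nabla g(\zeta)|^3}\int\frac{d\sigma(z)}{|\zeta-z|^3}.$$

**Lemma 4.** *We have*
$$\int \frac{U^{1/3}}{D}\,dm\le200,\qquad \int\log D\,dm\le\frac{(2q(s)+1)s}{\pi}.$$

*Proof.* **Step 1: replacing $\sigma$ by $m$.** Let $B(\zeta,\rho)$ denote the open disc, and put
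$$\mathcal M(\zeta)=\sup_{\rho>0}\frac{\sigma(B(\zeta,\rho))}{m(B(\zeta,3\rho))}.$$
A compact subset of $\{\mathcal M>y\}$ is covered by finitely many discs $B$ with $\sigma(B)>y\,m(3B)$. A disjoint subfamily can be chosen whose triples still cover it. Hence $m\{\mathcal M>y\}\le1/y$, and
$$\int\mathcal M^{2/3}dm\le3.\tag{3.1}$$

**Step 2: the mass of a disc.** For $t\ge4s$, put $R_t(\zeta)=\operatorname{dist}(\zeta,\{g\ge t\})$. This increases with $t$.

The measure $m$ is the Riesz measure of $s^{-1}\int_{2s}^{3s}(g-t)^+dt$, a subharmonic function lying between $0$ and $g$. Comparing its means on the circles of radii $\rho$ and $e\rho$ about $\zeta$ gives
$$m(B(\zeta,\rho))\le\max_{|z-\zeta|\le e\rho}g(z)\le4s+\int_{4s}^\infty\mathbf 1_{\{R_t(\zeta)\le e\rho\}}\,dt .$$
Therefore
$$\int\frac{d\sigma(z)}{|\zeta-z|^3}=3\int_{d}^\infty\sigma(B(\zeta,\rho))\frac{d\rho}{\rho^4}\le\mathcal M\Big(\frac{4s}{d^3}+(3e)^3\int_{4s}^\infty\frac{dt}{R_t^3}\Big).$$
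Multiply by $r^3/s$ and split the last integral dyadically. This gives
$$U\le D^3\mathcal M\,Y,\qquad Y=256+(3e)^3\sum_{j\ge2}2^j\Big(\frac r{R_{2^js}}\Big)^3.\tag{3.2}$$

**Step 3: Hardy's inequality.** Ancona's inequality [Anc] states that, for a simply connected domain $V\subsetneq\mathbb C$ and $f\in W_0^{1,2}(V)$,
$$\int_V\frac{|f|^2}{\operatorname{dist}(\cdot,\partial V)^2}\,dA\le16\int_V|\nabla f|^2dA .$$
By the maximum principle, every component $V$ of $\{g<t\}$ is simply connected. In it, the distance to $\partial V$ equals $R_t$.

Apply the inequality in each component to the Lipschitz function $f=\min\{(t-g)^+,\,t-3s\}$. By (2.2), its total Dirichlet integral is $2\pi(t-3s)$. Hence, for $t\ge4s$,
$$\int\Big(\frac r{R_t}\Big)^2dm=\frac s{2\pi}\int_{2s<g<3s}\frac{dA}{R_t^2}\le\frac{16s}{t-3s}\le\frac{64s}{t}.$$
Since $x\mapsto x^{2/3}$ is subadditive,
$$\int Y^{2/3}dm\le256^{2/3}+64(3e)^2\sum_{j\ge2}2^{-j/3}<13300 .$$
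Now (3.1), (3.2) and Cauchy–Schwarz give $\int U^{1/3}D^{-1}dm\le\sqrt{3\cdot13300}<200$.

**Step 4: the factor $D$.** For large $t$, put $\psi(\theta+it)=\Phi^{-1}(e^{t-i\theta})$. Continue $\psi$ downward along the gradient lines of $g$, so that $g(\psi(\theta+it))=t$. The line labelled $\theta$ continues through all levels $t>s$ and avoids $\Sigma$, unless it runs into a point of $\Sigma$ above level $s$.

A critical point of multiplicity $k$ receives at most $k+1\le2k$ descending lines. Any other point receives at most one. So the exceptional labels, together with $0$, form a set $\Theta\subset\mathbb R/2\pi\mathbb Z$ with at most $2q(s)+1$ elements.

On the union of half-strips $\{\theta\notin\Theta,\ t>s\}$, the map $\psi$ is holomorphic, since it locally inverts a branch of $i\log\Phi$. It is injective, since distinct gradient lines do not meet. It omits $K$, and $|\psi'|=1/|\nabla g|$.

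Thus $\psi$ carries the measure $d\theta\,dt/(2\pi s)$ on $\{2s<t<3s\}$ to a restriction of $m$. This restriction is all of $m$, because both measures have mass one.

Apply Koebe's one-quarter theorem on the disc about $\theta+it$ of radius $\ell=\min(s,\operatorname{dist}(\theta,\Theta))$. It gives $d\ge\ell/(4|\nabla g|)$, so
$$\log D\le\log^+\frac{s}{\operatorname{dist}(\theta,\Theta)} .$$
The integral of the right side against $d\theta/2\pi$ is at most $|\Theta|s/\pi$. ∎

## 4. Upper bounds

Assume $\Lambda<\infty$. Let $w$ be a positive continuous weight on $K$, extended to a positive continuous function on $\mathbb C$. Write $W_n(w)=\inf_P\|wP\|_K$.

By Hahn–Banach and the Riesz theorem, there are a probability measure $\sigma_n$ on $K$ and a complex measure $\nu_n$ with $|\nu_n|=w\sigma_n$ such that
$$\int z^j\,d\nu_n=0\quad(0\le j<n),\qquad\int z^n\,d\nu_n=W_n(w).$$
The Cauchy transform
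$$h_n(\zeta)=\int\frac{d\nu_n(z)}{\zeta-z}=W_n(w)\,\zeta^{-n-1}+\cdots$$
is meromorphic in $\Omega_0$. Its only possible poles are simple poles at points of $X$.

For $k\ge2$, put
$$v_{n,k}=\log\frac{|h_n^{(k)}|\,e^{ng}}{n^k|\nabla g|^{k+1}} .$$
The function $h_n^{(k)}/(2\partial g)^{k+1}$ behaves like $\pm(n+1)\cdots(n+k)W_n(w)\zeta^{-n}$ at infinity. It has at most $k+1$ poles for each entry of $\Sigma$. Hence $v_{n,k}-(k+1)G$ is subharmonic in $\Omega_0$. Moreover, by (2.3), the function
$$t\longmapsto\int v_{n,k}\,d\omega_t+(k+1)\sum_{a\in\Sigma}(g(a)-t)^+\tag{4.1}$$
is nonincreasing and is at least $\log W_n(w)$.

### Proof of Theorem 1(a)

Take $w=1$, $k=2$, $s=1/n$ and $\sigma=\sigma_n$. On the collar $ng\le3$, so $e^{v_{n,2}}\le2e^3U$. For $t\ge s$, the sum in (4.1) is at most $\Lambda-sq(s)$.

Average (4.1) over $2s<t<3s$, and use Lemma 4 and the concavity of the logarithm:
$$\log W_n\le\log(2e^3)+3\log200+\frac{3(2q(s)+1)s}{\pi}+3\big(\Lambda-sq(s)\big).$$
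Since $6/\pi<3$ and $s\le1$, it follows that
$$W_n\le2e^{3+3/\pi}\,200^3\,e^{3\Lambda}<C_0e^{3\Lambda}.\qquad∎$$

### The asymptotic bound

Return to a general positive continuous $w$, still with $s=1/n$ and $\sigma=\sigma_n$. Fix $\varepsilon>0$. Split the integral for $h_n''$ according to whether $|z-\zeta|$ is small. Uniform continuity of $w$ gives, on the collar,
$$e^{v_{n,2}}\le2e^3(1+\varepsilon)\,w\,D^3\Big(\frac{U^{1/3}}D+C_\varepsilon\frac{s^{2/3}}{|\nabla g|}\Big)^3 .$$
The collar has bounded area, so $\int|\nabla g|^{-2}dm=O(1/s)$. The last term in the parentheses therefore has integral $O(s^{1/6})$. Lemma 4, (2.4) and the weak convergence $m_s\to\omega$ now give
$$\limsup_n\int v_{n,2}\,dm_{1/n}\le\log(C_0S),\qquad\int v_{n,2}^+\,dm_{1/n}=O(1).\tag{4.2}$$

**Lemma 5.** *Every sequence of degrees tending to infinity has a subsequence along which $W_n(w)\to W\in(0,\infty)$ and $h_n\Phi^n\to H$ locally uniformly on the universal cover of $\Omega$. The limit $H$ has at most simple poles at $X$, and $H\sim W/\zeta$ at infinity. For each fixed $k$,*
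$$e^{v_{n,k}}\longrightarrow|H|/|\nabla g|$$
*locally uniformly in $\Omega_0\setminus(\Sigma\cup\{\infty\})$.*

*Proof.* By (4.2), there are levels $t_n\to0$ with $\int v_{n,2}^+d\omega_{t_n}=O(1)$. Majorize $v_{n,2}-3G$ in $\Omega_{t_n}$ by the Poisson integral of $v_{n,2}^+$, and apply Harnack's inequality. For large $n$, this gives
$$|h_n''|\le Cn^2e^{-(n+3)g}$$
on each compact subset of $\Omega_0\setminus\Sigma$. The compact subset may contain $\infty$.

Fix a finite point $z_0\in\Omega_0\setminus\Sigma$. Only finitely many gradient lines run into points of $\Sigma$ above level $g(z_0)$. We can therefore choose a nearby point $z_1$, almost in the direction of $\nabla g(z_0)$, whose ascending gradient line reaches infinity and avoids $\Sigma$.

Join each point near $z_0$ to $z_1$ by a segment, and then follow this line. On these paths $|dz|\le Ce^g\,dg$. Integrating twice from infinity yields
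$$|h_n'|\le Cne^{-(n+2)g},\qquad|h_n|\le Ce^{-(n+1)g}.$$

Thus $H_n=h_n\Phi^n$ is locally bounded off $\Sigma\cup\{\infty\}$. At those points apply the maximum principle to $H_n$, or to $(\zeta-x)H_n$ if the point is $x\in X$. Montel's theorem then gives $H$ and $W$, and $W\ge\min_Kw>0$.

Finally, differentiating $h_n=H_n\Phi^{-n}$ gives
$$n^{-k}h_n^{(k)}\Phi^n=(-2\partial g)^kH_n+O(1/n)$$
locally uniformly. ∎

### Proof of Theorem 2(a)

First let $p=\infty$, with $w$ positive and continuous. Apply Lemma 5 to a sequence realizing the upper limit. The function $v=\log(|H|/|\nabla g|)$ has $v(\infty)=\log W$, and $v-G$ is subharmonic in $\Omega_0$.

Choose $\tau>0$ so that $L_\tau$ avoids $\Sigma$ and the zeros of $H$. By Lemma 5, the monotonicity of (4.1), and (4.2),
$$\log W-\Lambda\le\int v\,d\omega_\tau=\lim_n\int v_{n,2}\,d\omega_\tau\le\log(C_0S)+3\sum_{a\in\Sigma}\min(g(a),\tau).$$
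Letting $\tau\to0$ gives $W\le C_0e^\Lambda S$.

An upper semicontinuous weight is a decreasing limit of positive continuous weights. Monotone convergence therefore settles $p=\infty$.

For $p<\infty$, we argue as in [AZ, Proposition 2.3]. The Gibbs variational formula for relative entropy states that
$$S=\inf\Big\{\exp\Big(-\int\log f\,d\omega\Big):\ f\in C(K),\ f>0,\ \int f\,d\mu=1\Big\}.$$
Every such $f$ satisfies $\|P\|_{L^p(\mu)}\le\|f^{-1/p}P\|_K$. Apply the case already proved to the weight $f^{-1/p}$, and take the infimum over $f$. ∎

## 5. The converse: proof of Theorem 2(b)

It suffices to treat $p=2$. For $2<p<\infty$, replace $\mu$ by $w^{2/p}\omega+\varepsilon\mu_s$. For $p=\infty$, use $w^2(\omega+\varepsilon\kappa)$, where $\kappa$ is a discrete probability measure whose atoms form a dense subset of $\{w>0\}$. In each case the new measure has support $K$, and its $S_2$ equals the original $S_p$. By Hölder's inequality, its $L^2$ norm is at most $1+O(\varepsilon)$ times the original norm.

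Assume, then, that $S>0$ and $\sup_nW_{2,n}<\infty$. Let $P_n$ be the monic orthogonal polynomials, and note that $\log w\in L^1(\omega)$.

### Step 1: $g$ is continuous

Let $z_{n,l}$ be the zeros of $P_n$, and put $u_n=\log|P_n|-ng$. This function is subharmonic and bounded above in $\Omega$, with $u_n(\infty)=0$.

Since $2\log^+|P_n|\le|P_n|^2w+|\log w|$, the integrals $\int u_n^+d\omega$ are bounded. Subharmonicity gives $\int u_n^+d\omega_t\le\int u_n^+d\omega$. It also shows that $u_n$ has nonnegative mean for both measures. Hence, for every $t>0$,
$$\int|u_n|\,d(\omega+\omega_t)\le C,\qquad\sum_lg(z_{n,l})=\int u_n\,d\omega\le C.\tag{5.1}$$

Suppose $g$ is discontinuous at $x$. Then $x\in\operatorname{supp}\omega$. Since $g\ge0$ is upper semicontinuous, $g(x)=2t$ for some $t>0$.

The set $\{g\le t\}$ is thin at $x$, and so is its union with the polar set $X$. A planar set that is thin at a point misses arbitrarily small circles about that point [AG, §7.3]. So there are arbitrarily small circles about $x$ that lie in $\Omega\cap\{g>t\}$. Since $\omega$ has no atoms, these circles bound infinitely many disjoint annuli $V_j$ with $0<\omega(V_j)<1$.

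The function $\eta_j=(t-g)^+\mathbf 1_{V_j}$ has compact support in $V_j$, where it equals $\max(g,t)-g$. Therefore
$$\eta_j(z)=\int_{V_j}\log|z-y|\,d(\omega_t-\omega)(y).$$
Let $N_{n,j}$ be the number of zeros of $P_n$ in $V_j$. Fubini's theorem gives
$$\begin{aligned}\int_{V_j}u_n\,d(\omega_t-\omega)&=\sum_l\eta_j(z_{n,l})-n\int\eta_j\,d\omega\\&=t\big(N_{n,j}-n\omega(V_j)\big)-\sum_{z_{n,l}\in V_j}\min(g(z_{n,l}),t).\end{aligned}$$
By (5.1), it follows that $\sum_j\operatorname{dist}(n\omega(V_j),\mathbb Z)\le2C/t$ for every $n$.

However, $\pi\operatorname{dist}(n\alpha,\mathbb Z)\ge\sin^2(\pi n\alpha)$, and the right side has Cesàro mean $1/2$ whenever $0<\alpha<1$. Averaging over $n$ shows that there can be only finitely many $V_j$. This contradiction proves that $g$ is continuous.

### Step 2: a Vandermonde determinant

Fix a noncritical value $t>0$, and put $PW_t=\sum_c(g(c)-t)^+$. By (2.3),
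$$\int\log|\nabla g|\,d\omega_t=PW_t-t.$$

The set $L_t$ consists of finitely many analytic Jordan curves, with $\omega_t$-masses $\alpha_j$. Parametrize the $j$th curve by an analytic map $\gamma_j$ on the unit circle with $|\gamma_j'|=\alpha_j/|\nabla g|$. Then $\gamma_j$ carries normalized arc length to the normalized restriction of $\omega_t$.

For large $N$, choose integers $N_j=\alpha_jN+O(1)$ with sum $N$. Given $|\xi|=1$, let $z_1,\dots,z_N$ be the points $\gamma_j(\xi e^{2\pi il/N_j})$, $0\le l<N_j$. We claim that, uniformly in $\xi$,
$$\sum_{a\ne b}\log|z_a-z_b|=N(N-1)t+N\log N+N\,PW_t+O(1).\tag{5.2}$$

To prove this, modify the kernel $\log|z-z'|$ by subtracting $\log|\gamma_j^{-1}(z)-\gamma_j^{-1}(z')|$ when both points lie on the $j$th curve. The subtracted terms have mean zero, and their off-diagonal sum is $\sum_jN_j\log N_j$.

The modified kernel is real analytic. By the periodic trapezoidal rule, its full double sum differs by $O(1)$ from $\iint\log|z-z'|\,d\beta\,d\beta$, where $\beta=(N_j/\alpha_j)\,\omega_t$ on the $j$th curve. The measure $\beta-N\omega_t$ has mass zero and bounded density. By (2.1), this double integral is therefore $N^2t+O(1)$.

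The diagonal terms of the modified kernel sum to
$$\sum_jN_j\log\alpha_j-N(PW_t-t)+O(1).$$
Since $\sum_jN_j\log(N_j/\alpha_j)=N\log N+O(1)$, the claim (5.2) follows.

### Step 3: Hadamard's inequality

Let $\omega^z$ be the harmonic measure of $\Omega_0$ at $z$, and put $\widetilde w(z)=\exp\int\log w\,d\omega^z$. Subharmonicity and Jensen's inequality give
$$|P_n(z)|^2e^{-2ng(z)}\widetilde w(z)\le\int|P_n|^2w\,d\omega^z.$$
The mean value property then yields
$$\int|P_n|^2\widetilde w\,d\omega_t\le e^{2nt}W_{2,n}^2,\qquad\int\log\widetilde w\,d\omega_t=\log S.\tag{5.3}$$

Fix a finite set $X'\subset X\cap\Omega_t$ and $\varepsilon>0$. Around the points $x\in X'$ choose discs $B_x$, with disjoint closures in $\Omega_t$, on which $g\ge g(x)-\varepsilon$. They have positive $\mu$-measure because $\operatorname{supp}\mu=K$.

Choose $\xi$ uniformly at random. To the points of Step 2, add one random point in each $B_x$, with law $\mu|_{B_x}/\mu(B_x)$. There are now $N'=N+|X'|$ points. Give the original points the weights $\rho_a=\widetilde w(z_a)$ and the new points the weight $\rho_a=1$.

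Each new point $y$ adds $2Ng(y)+O(1)$ to the sum in (5.2). So the logarithm of $Q=\prod_a\rho_a\prod_{a\ne b}|z_a-z_b|$ is at least
$$N'(N'-1)t+N\log N+N\Big(\log S+PW_t+2\sum_{x\in X'}(g(x)-\varepsilon-t)\Big)-O(1).$$

The Vandermonde determinant equals $\det[P_n(z_a)]_{0\le n<N',\,a}$. Hadamard's inequality therefore gives
$$Q\le\prod_{n<N'}\sum_a\rho_a|P_n(z_a)|^2 .$$
By (5.3), the $n$th factor has expectation at most $(N+C)e^{2nt}W_{2,n}^2$, where $C$ does not depend on $n$ or $N$. Take logarithms and expectations, and use concavity. We obtain
$$\liminf_{N\to\infty}\frac2N\sum_{n<N}\log W_{2,n}\ge\log S+PW_t+2\sum_{x\in X'}(g(x)-\varepsilon-t).$$
Let $\varepsilon\to0$ and $t\to0$, and take the supremum over $X'$. This gives
$$2\log\limsup_n W_{2,n}\ge\log S+PW+2BC,$$
and completes the proofs of Theorems 1 and 2. ∎

## 6. Exact asymptotics: proof of Theorem 3

We may assume $K=\mathbb C\setminus\Omega$. Then $X$ is empty and $\Sigma$ is finite.

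### Boundary coordinates

Let $\alpha_j$ be the harmonic measures of the components of $K$. Let $\Gamma=\bigsqcup_j\mathbb R/2\pi\alpha_j\mathbb Z$, which has total length $2\pi$.

For small $t_0$, the set $\{0<g<t_0\}$ is a union of annuli. It has a conformal parametrization $\psi(\theta+it)$, $\theta\in\Gamma$, $0<t<t_0$, with $g\circ\psi=t$. In these coordinates $|\psi'|=1/|\nabla g|$ and $d\omega_t=d\theta/2\pi$. The local branches of $\Phi$ are $ce^{t-i\theta}$ with $|c|=1$. We write $F(\theta+it)$ for $F(\psi(\theta+it))$. For small $t$, Koebe's theorem gives
$$\operatorname{dist}(\psi(\theta+it),K)\ge t\,|\psi'(\theta+it)|/4.\tag{6.1}$$

A Riemann map onto a bounded domain whose boundary has finite length has its derivative in $H^1$ [Pom, Ch. 10]. Apply this, after an inversion, to the complement of each component of $K$, and use Schwarz reflection. It follows that $\psi'$ has a finite nonzero nontangential limit almost everywhere on $\Gamma$. This is our only use of finite length.

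Call a compact set $E\subset\Gamma$ *good* if these limits exist on $E$, and the convergence is uniform over $E$ in every fixed cone. By Egorov's theorem, some increasing union $\Gamma'$ of good sets has full measure.

On a good set $E$, the boundary functions $\psi$ and $\psi'$ are continuous. Integrating $\psi'$ along two sides of a triangle gives
$$\psi(\theta'+it)-\psi(\theta+it)=(\psi'(\theta)+o(1))(\theta'-\theta)\tag{6.2}$$
uniformly for $\theta,\theta'\in E$ and $t\ge0$, as $|\theta-\theta'|+t\to0$.

Suppose that distinct points $\theta,\theta^*\in\Gamma'$ have the same image. Small half-discs at these points have disjoint images. The images contain sectors of opening arbitrarily close to $\pi$, around the directions $i\psi'(\theta)$ and $i\psi'(\theta^*)$ respectively. Hence $\psi'(\theta)/\psi'(\theta^*)<0$. In particular, each $\theta\in\Gamma'$ has at most one such *partner* $\theta^*$.

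For a good set $E\subset\Gamma'$, (6.2) shows that $I_E=\{\theta\in E:\theta^*\in E\}$ is compact. It also shows that the partner map on $I_E$ is bi-Lipschitz and uniformly differentiable, with
$$\frac{d\theta^*}{d\theta}=\frac{\psi'(\theta)}{\psi'(\theta^*)}<0.\tag{6.3}$$
The precise definition of the norm in Theorem 3 is
$$\|F\|_*=\operatorname*{ess\,sup}_{\theta\in\Gamma}\big(|F(\theta)|+|F(\theta^*)|\big),$$
where the second term is zero if $\theta$ has no partner.

### Reduction to two inequalities

For a character $\chi$ of $\pi_1(\Omega)$, let $M(\chi)$ be the infimum of $\|F\|_*$ over bounded analytic $F$ with character $\chi$ and $F(\infty)=1$.

Every character near the identity belongs to a function $e^{u+i\tilde u}$, where $u$ is a small linear combination of the harmonic measures of the components. Multiplying by these functions shows that $M$ is finite and continuous on the character torus.

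Put $F_n=T_n\Phi^{-n}$, so that $|F_n|\le W_n=O(1)$ by Theorem 1. Given any subsequence, pass to a further one along which $W_n\to W$, $F_n\to F_\infty$, the characters of $F_n$ tend to some $\chi$, and Lemma 5 holds with $w=1$. Then $M_n\to M(\chi)$, and $H$ has character $\chi^{-1}$. To prove $W_n-M_n\to0$, it suffices to show that
$$\|F_\infty\|_*\le W\le\|F\|_*\tag{6.4}$$
for every $F$ admissible for $M(\chi)$.

### The first inequality in (6.4)

We need an oscillation statement.

*Let $I$ be a compact subset of an open interval, and let $\varphi:I\to\mathbb R$ be uniformly differentiable with continuous derivative $\varphi'>0$. If the functions $f_n$ are analytic and uniformly bounded in a rectangle above the interval, then $f_ne^{in\varphi}\to0$ weak-star in $L^\infty(I)$.*

To see this, take $a\in L^1(I)$ and extend $b_n=ae^{in\varphi}$ by zero. For fixed $y$, we have $\|b_n(\cdot+y/n)-e^{iy\varphi'}b_n\|_1\to0$. Translating and averaging over $|y|\le y_0$ gives
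$$\int f_nb_n\,d\theta=\int_Ib_n(\theta)\,\frac1{2y_0}\int_{-y_0}^{y_0}f_n(\theta+y/n)e^{iy\varphi'(\theta)}\,dy\,d\theta+o(1).$$
Move the inner integral to the upper semicircle. By Jordan's lemma, its modulus is at most $\pi\|f_n\|_\infty/\min\varphi'$. Letting $n\to\infty$ and then $y_0\to\infty$ proves the statement.

Clearly $|F_\infty|\le W$, so only points with partners need attention. Let $I$ be a small compact piece of some $I_E$, and fix branches near $I$ and its partner set $I^*$. Since $T_n$ takes the same value at partners,
$$F_n(\theta^*)=\xi_n(\theta)F_n(\theta),\qquad\xi_n=c_ne^{in(\theta^*-\theta)},\quad|c_n|=1.$$

By (6.3) and the oscillation statement, $\xi_n^j\to0$ weak-star for $j\ne0$, and $F_n\xi_n^j\to0$ for $j\le-1$. Applying the statement in the variable $\theta^*$ gives $F_n\xi_n^j\to0$ for $j\ge2$. Bounded locally uniform convergence gives the two remaining weak-star limits:
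$$F_n\to F_\infty(\theta),\qquad F_n\xi_n\to F_\infty(\theta^*).$$

Let $\mathcal K_J(\xi)=\sum_{|j|<J}(1-|j|/J)\xi^j\ge0$ be the Fejér kernel, and let $|\beta|=1$. Pass to weak-star limits in the inequality $|F_n\mathcal K_J(\beta\xi_n)|\le W_n\mathcal K_J(\beta\xi_n)$. This gives
$$\big|F_\infty(\theta)+(1-1/J)\beta F_\infty(\theta^*)\big|\le W\quad\text{a.e. on }I.$$
Let $J\to\infty$, and let $\beta$ run through a countable dense set. We conclude that $\|F_\infty\|_*\le W$.

### The second inequality in (6.4)

Fix an admissible $F$ and an integer $k\ge2$. By Egorov's theorem, there is a good set $E\subset\Gamma'$, with $\delta=|\Gamma\setminus E|$ arbitrarily small, on which $|F(\theta+it)|\to|F(\theta)|$ uniformly and $|F(\theta)|+|F(\theta^*)|\le\|F\|_*$ everywhere. We claim that
$$\limsup_{t\to0}\ \sup_{z\in K}\int_E|F(\theta+it)|\frac{t^k|\psi'(\theta+it)|^{k+1}}{|\psi(\theta+it)-z|^{k+1}}\,d\theta\le\|F\|_*J_k,\tag{6.5}$$
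where $J_k=\int_{\mathbb R}(1+x^2)^{-(k+1)/2}dx$.

Take $t_j\to0$ and $z_j\to z$ in $K$. The point $z$ has at most two preimages in $E$. Outside fixed small neighbourhoods of them, the integral is $O(t_j^k)$.

In a small closed neighbourhood in $E$ of a preimage $\theta_0$, let $\theta_j$ minimize $|\psi(\theta+it_j)-z_j|$. Then $\theta_j\to\theta_0$. By (6.1), (6.2) and the triangle inequality,
$$|\psi(\theta+it_j)-z_j|\ge c\,(t_j+|\theta-\theta_j|)$$
on this neighbourhood. After the substitution $\theta=\theta_j+t_jx$, the integrand is therefore dominated by $C(1+|x|)^{-k-1}$.

The rescaled maps
$$\eta\longmapsto\frac{\psi(\theta_j+t_j\eta)-\psi(\theta_j)}{t_j\psi'(\theta_j)}$$
converge locally uniformly to the identity in the upper half-plane. They omit the correspondingly rescaled points $z_j$. By Hurwitz's theorem, any subsequential limit $\eta_0$ of those points is infinite or has $\operatorname{Im}\eta_0\le0$. The contribution near $\theta_0$ is thus asymptotically at most
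$$|F(\theta_0)|\int_{\mathbb R}|x+i-\eta_0|^{-k-1}dx\le|F(\theta_0)|J_k.$$
Summing over the preimages proves (6.5).

Now take $t=k/n$ and put $u_n=v_{n,k}+\log|F|$. On $L_t$,
$$e^{v_{n,k}}\le\frac{k!\,e^k}{k^k}\int\frac{t^k|\psi'|^{k+1}}{|\psi-z|^{k+1}}\,d\sigma_n(z).$$
Thus (6.5) gives
$$\limsup_n\int_Ee^{u_n(\theta+it)}\frac{d\theta}{2\pi}\le\kappa_k\|F\|_*,\qquad\kappa_k=\frac{k!\,e^kJ_k}{2\pi k^k}.\tag{6.6}$$
Since $J_k\sim\sqrt{2\pi/k}$, Stirling's formula shows that $\kappa_k\to1$.

To control $\Gamma\setminus E$, use Lemma 4 with $s=2t/5$ and $\sigma=\sigma_n$. By (6.1), $D=1$ on the collar and $e^{v_{n,k}}\le C_kU$ on $L_t$. Koebe's distortion theorem, applied to the univalent local branches of $\log(\psi-z)$, shows that $U$ varies by at most an absolute factor along each vertical segment across the collar.

Hence $\int_\Gamma e^{u_n(\theta+it)/3}d\theta=O(1)$. By Cauchy–Schwarz,
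$$\int_{\Gamma\setminus E}u_n^+(\theta+it)\,d\theta\le C\sqrt\delta,$$
where $C$ does not depend on $n$ or $E$.

Let $p_n$ be the harmonic function in $\Omega_t$ with boundary values $u_n^+\mathbf 1_{\Gamma\setminus E}$. For a fixed small $\tau>0$ and large $n$, Harnack's inequality gives $0\le p_n\le C_\tau\sqrt\delta$ on $L_\tau$.

The function $\exp(u_n-(k+1)G-p_n)$ is bounded and subharmonic in $\Omega_t$. Its mean on $L_\tau$ is therefore at most its boundary mean, so
$$\int e^{u_n-(k+1)G-p_n}\,d\omega_\tau\le\int_Ee^{u_n(\theta+it)}\frac{d\theta}{2\pi}+\delta .$$
Let $n\to\infty$ and then $\delta\to0$. Lemma 5 and (6.6) give
$$\frac1{2\pi}\int_{L_\tau}|FH|\,e^{-(k+1)G}\,|dz|\le\kappa_k\|F\|_* .$$

The product $FH$ is single-valued and analytic in $\Omega$, with $FH\sim W/z$ at infinity. By Cauchy's theorem, $W\le\frac1{2\pi}\int_{L_\tau}|FH|\,|dz|$. Since $\max_{L_\tau}G\to0$ as $\tau\to0$, we obtain $W\le\kappa_k\|F\|_*$. Letting $k\to\infty$ proves (6.4).

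### The connected case

There are now no characters, and we compute as in [BERW]. Put $\lambda=(1+|d\theta^*/d\theta|)^{-1}$ at points with partners, and $\lambda=1$ elsewhere. By (6.3), this is the boundary modulus prescribed for $\varrho$. At partners, $\lambda(\theta)+\lambda(\theta^*)=1$.

Changing variables by the partner map gives
$$\int_\Gamma\frac{|F|}{\lambda}\frac{d\theta}{2\pi}=\int_\Gamma\big(|F(\theta)|+|F(\theta^*)|\big)\frac{d\theta}{2\pi}\le\|F\|_* .$$
Taking $F=1$ shows that $\log\lambda$ is integrable and that $1\le1/\varrho(\infty)\le2$.

For any admissible $F$, Jensen's inequality now gives $\|F\|_*\ge1/\varrho(\infty)$. Equality requires that $F$ be outer and that $|F|/\lambda$ be constant. The function $\varrho/\varrho(\infty)$ does attain equality, so it is the unique minimizer.

By (6.4), every subsequential limit $F_\infty$ equals $\varrho/\varrho(\infty)$, and $W_n\to1/\varrho(\infty)$. ∎

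## References

[AZ] G. Alpan and M. Zinchenko, *A four-way Szegő theorem for $L^p$ extremal polynomials on subsets of $\mathbb R$*, arXiv:2608.17321.

[Anc] A. Ancona, *On strong barriers and an inequality of Hardy for domains in $\mathbb R^n$*, J. London Math. Soc. 34 (1986).

[An1] V. Andrievskii, *Chebyshev polynomials on a system of continua*, Constr. Approx. 43 (2016).

[An2] V. Andrievskii, *On Chebyshev polynomials in the complex plane*, Acta Math. Hungar. 152 (2017).

[AN] V. Andrievskii and F. Nazarov, *On the Totik–Widom property for a quasidisk*, Constr. Approx. 50 (2019).

[AG] D. Armitage and S. Gardiner, *Classical Potential Theory*, Springer, 2001.

[Bay] T. Bayraktar, *The Parreau–Widom constant and critical escape in polynomial dynamics*, arXiv:2612.01919.

[BERW] B. Buchecker, B. Eichinger, O. Rubin and A. Wennman, *Chebyshev polynomials on a Jordan arc*, arXiv:2608.13445.

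[Chr] J. S. Christiansen, *Szegő's theorem on Parreau–Widom sets*, Adv. Math. 229 (2012).

[CSYZ] J. S. Christiansen, B. Simon, P. Yuditskii and M. Zinchenko, *Asymptotics of Chebyshev polynomials, II: DCT subsets of $\mathbb R$*, Duke Math. J. 168 (2019).

[CSZ1] J. S. Christiansen, B. Simon and M. Zinchenko, *Asymptotics of Chebyshev polynomials, I: subsets of $\mathbb R$*, Invent. Math. 208 (2017).

[CSZ2] J. S. Christiansen, B. Simon and M. Zinchenko, *Asymptotics of Chebyshev polynomials, IV: comments on the complex case*, arXiv:1812.10667.

[CSZ3] J. S. Christiansen, B. Simon and M. Zinchenko, *Widom factors and Szegő–Widom asymptotics, a review*, arXiv:2112.06450.

[MRW] E. Miña-Díaz, O. Rubin and A. Wennman, *Norms of Chebyshev and Faber polynomials on curves with corners and cusps*, arXiv:2509.22588.

[Pom] Ch. Pommerenke, *Boundary Behaviour of Conformal Maps*, Springer, 1992.

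[Ran] T. Ransford, *Potential Theory in the Complex Plane*, Cambridge University Press, 1995.

[TY] V. Totik and P. Yuditskii, *On a conjecture of Widom*, J. Approx. Theory 190 (2015).

[Wid] H. Widom, *Extremal polynomials associated with a system of curves in the complex plane*, Adv. Math. 3 (1969).
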